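\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}

\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\bb}{\mathbf b}\newcommand{\fm}{\mathfrak m}\newcommand{\sH}{\mathsf H}
\newcommand{\wT}{{}^{w}T^{*}}
\DeclareMathOperator{\WF}{WF}\DeclareMathOperator{\Op}{Op}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\sgn}{sgn}

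\begin{document}

\title[Waves on stratified spaces]{Propagation and diffraction of singularities on stratified spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the singularities of waves on a compact stratified space of arbitrary depth with an iterated edge metric. They travel along generalized geodesics, which keep their tangential momentum when they hit a stratum. Unless the solution concentrates on that stratum, its strongest singularities turn through a generalized geodesic of length $\pi$ of the link. For almost every pole and at all times, the other diffracted singularities of the fundamental solution are weaker than the direct ones by almost half the dimension of the link. We also prove the Poisson relation. Results of this kind were known in depth one and on manifolds with corners.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

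This paper is concerned with the singularities of the solutions of
\begin{equation}\label{eq:wave}
(\partial_t^2+\Delta)u=0
\end{equation}
on a compact stratified space $X$ of dimension $n$. Near a point of a singular stratum $S$, such a space is the product of an open subset of $S$ and a cone over a compact space $\hat Z$, the link, which is itself stratified. The number of iterations, called the depth, is arbitrary. The metric is modelled on $g_S+dr^2+r^2k$, where $k$ is a metric of the same kind on $\hat Z$, and $\Delta\geq0$ is the Friedrichs or the Neumann Laplacian.

Our starting point is the work of Lescure and Vassout \cite{LV}. They solve the evolution equation of an elliptic operator on a Lie groupoid by Fourier integral operators, so that singularities follow a Hamiltonian flow, and they name singular spaces as a field of application. On a stratified space their theorem applies through the groupoid of \cite{DLR}. It therefore concerns complete metrics, for which no wave ever reaches a singular stratum. In \eqref{eq:wave} the strata are reached in finite time, and one incoming ray produces a whole family of outgoing ones. The problem becomes:

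\medskip
$(\mathcal D)$ \emph{Along which curves do the singularities travel? Among the rays produced at a stratum, which ones carry the strongest singularities?}
\medskip

For a smooth boundary the answer is classical \cite{MS,Hor}. Product cones over closed manifolds were analysed by Cheeger and Taylor \cite{CT}. Melrose and Wunsch \cite{MW} answered both questions for conic manifolds, and Melrose, Vasy and Wunsch \cite{MVW1} for edge manifolds, which are the spaces of depth one. Hintz \cite{Hin} treats cone points with time dependent coefficients. For smooth metrics on manifolds with corners, the first question was answered by Lebeau \cite{Leb} in the analytic category and by Vasy \cite{Vas} in the $C^\infty$ one, and the second in \cite{MVW2}. To our knowledge both questions have remained open for general stratified spaces, already in depth two. We answer them in every depth.

The phase space $\Sigma$ consists of the unit covectors on the regular part of $X$ and of the covectors $\eta\in T^*S$ with $|\eta|\leq1$ on each singular stratum. In Section \ref{sec:geod} we define \emph{generalized geodesics}. They are continuous curves in $\Sigma$ which follow the geodesic flow on the regular part. At a point of $T^*S$ they are tangent to the geodesic flow of $S$ if $|\eta|=1$, and they leave $S$ at once if $|\eta|<1$. Points of the second kind are called \emph{hyperbolic}.

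We consider families $u=u_h$ of solutions such that $U=(u,\frac hi du)$ is polynomially bounded in $L^2$ as $h\to0$. The set $\WF^s(u)\subset\RR\times\Sigma$ records where $U$ fails to be microlocally $O(h^s)$, at the time frequency $-1/h$. For a fixed solution it measures $s$ derivatives in $L^2$, in the Besov sense. The closure $\WF^\infty(u)$ of $\bigcup_s\WF^s(u)$ is then, on the regular part, the negative frequency half of the usual wave front set. The other half is obtained from $\bar u$.

\begin{introthm}\label{thm:A}
For every $s\in\RR\cup\{\infty\}$, the set $\WF^s(u)$ is a union of graphs of generalized geodesics $\RR\to\Sigma$.
\end{introthm}

A generalized geodesic through a hyperbolic point has an incoming and an outgoing direction, which are points of the link. Theorem \ref{thm:A} imposes no relation between them. The next result does.

\begin{introthm}\label{thm:B}
Let $q_0=(y_0,\eta_0)\in T^*S$ be hyperbolic, with $\dim\hat Z\geq1$, and let $t_0,s\in\RR$. Assume that for some $\varepsilon\in(0,1)$ and some neighbourhood $\cN$ of $(t_0,y_0)$ in $\RR\times X$,
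\begin{equation}\label{eq:NC}
\|U\|_{L^2(\cN\cap\{r\leq h^{1-\varepsilon}\})}=O(h^{s+1/2}).
\end{equation}
Suppose that $\WF^{s'}(u)$, for some $s'<s$, contains a generalized geodesic leaving $q_0$ at time $t_0$ in the direction $\theta_+$. Then $\WF^s(u)$ contains a generalized geodesic arriving at $q_0$ at time $t_0$ from a direction $\theta_-$ which is joined to $\theta_+$ by a generalized geodesic of length $\pi$ of the link at $y_0$.
\end{introthm}

We then call the outgoing geodesic a \emph{geometric continuation} of the incoming one. Some assumption is needed, since a wave can focus on the stratum. Condition \eqref{eq:NC} takes the place of the nonfocusing condition of \cite{MW,MVW1}. It has the advantage that it can be checked by averaging.

\begin{introthm}\label{thm:C}
For almost every $o\in X$, the fundamental solution $u^o=\cos(t\sqrt\Delta)\delta_o$ satisfies \eqref{eq:NC} at every time and at every point of every singular stratum, for all $s<-\frac n2+\frac12\dim\hat Z$.
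\end{introthm}

The direct wave has regularity $-n/2$. So the outgoing singularities of $u^o$ which are not geometric continuations of incoming ones are weaker by almost $\frac12\dim\hat Z$ derivatives. This is the gain found in \cite{CT,MW,MVW1}. Here it holds in any depth and after any number of diffractions. Theorem \ref{thm:A} also yields the Poisson relation, which is due to \cite{Cha,DG} for closed manifolds and to \cite{Wun} for conic ones.

\begin{introthm}\label{thm:D}
The lengths of the closed generalized geodesics form a closed set $\mathcal L\subset(0,\infty)$ which is bounded away from $0$. The distribution $\Tr\cos(t\sqrt\Delta)$ is smooth outside $\{0\}\cup\pm\mathcal L$.
\end{introthm}

Let us describe the proofs and their debts. The compressed phase space comes from \cite{MS,Leb,Vas}. From \cite{Vas} we take the use of $b$-operators together with the Dirichlet form. From \cite{MW,MVW1} we take symbols which are constant on the links, and the role of the radial points.

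Three devices make the depth irrelevant. First, we quantize by averaging flows that preserve the stratification, in the manner of \cite{ALN,AS}. Pullback commutes with $d$, so all the commutators needed come from one identity (Section \ref{sec:calc}). Second, this identity gives a minimum principle for the wave front set, which treats elliptic, hyperbolic and glancing points of all strata at once. Proximal aiming, a construction from control theory \cite{CLSW}, turns it into trajectories (Section \ref{sec:prop}). Third, we cross the radial points with Lyapunov functions regularized at a logarithmic scale, which do not require a geodesic flow on the link (Section \ref{sec:geom}).

Two refinements are not addressed. As in \cite{Leb,Vas}, a generalized geodesic may glide along any stratum, so we prove nothing about shadows. As in \cite{MVW2}, the geodesic of length $\pi$ in Theorem \ref{thm:B} may itself be diffracted in the link. Examples are listed at the end of the paper.

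\section{Notation and reminders}

\noindent\textbf{Stratified spaces.} The space $X$ is given through its resolution \cite{ALMP,DLR}. This is a compact manifold with corners $M$ whose boundary hypersurfaces carry compatible fibrations, and $X$ is obtained by collapsing the fibres. The interior $M^\circ$ is the regular stratum. We only use the following inductive description. The preimage of a point of a singular stratum $S$ has a neighbourhood, called a \emph{chart},
\[
Y\times[0,r_0)\times Z\ni(y,r,\theta).
\]
Here $Y$ is a coordinate ball of $S$ and $Z$ is the resolution of the link $\hat Z$. The hypersurface $\{r=0\}$ is fibred over $Y$. The other fibres are the sets $\{y\}\times\{r\}\times Z'$, with $Z'$ a fibre in $Z$. We write $\nu=\dim Z$, and allow $\nu=0$, which corresponds to a boundary. At a regular point a chart has only the variables $y$.

\medskip\noindent\textbf{Metrics.} The smooth one-forms on $M$ which vanish on the fibres are the sections of a vector bundle, the wedge cotangent bundle $\wT M$ \cite{AG}. In a chart its elements are
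\[
\alpha=\eta\cdot dy+\xi\,dr+r\zeta,\qquad \zeta\in\wT Z .
\]
An \emph{iterated edge metric} is a smooth positive definite section $g$ of $S^2(\wT M)$ such that every singular point has a chart in which
\begin{equation}\label{eq:metric}
g=g_S+dr^2+r^2k_y+r\,g_1 .
\end{equation}
Here $g_S$ is a metric on $Y$, $k_y$ is a smooth family of iterated edge metrics on $Z$, and $g_1$ is a smooth section of $S^2(\wT M)$. Only such charts are used below. Integrals and divergences refer to the volume of $g$.

\medskip\noindent\textbf{Functions and vector fields.} Let $\cO(M)$ be the space of real smooth functions which are constant on the fibres. Their differentials are smooth sections of $\wT M$. Let $\cV(M)$ be the space of smooth vector fields, tangent to the boundary, whose flows map fibres to fibres. These flows act smoothly on $\wT M$. Hence, for $V\in\cV(M)$, the tensor $L_Vg$ is a smooth section of $S^2(\wT M)$, and $\dv V$ is smooth on $M$.

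In a chart, after multiplication by a cutoff function of $(y,r)$,
\[
y_j,\ r,\ r\varphi\in\cO(M),\qquad \partial_{y_j},\ r\partial_r,\ W\in\cV(M),
\]
for $\varphi\in\cO(Z)$ and $W\in\cV(Z)$. By induction, finitely many elements of $\cO(M)$ separate the points of $X$, and finitely many elements of $\cV(M)$ span the $b$-tangent bundle ${}^bTM$.

\medskip\noindent\textbf{The Laplacian.} Let $\cH$ be either $H^1(M^\circ,g)$ or $H^1_0(M^\circ,g)$. Let $\Delta$ be the self-adjoint operator associated with the form $\int|du|^2$ on $\cH$.

Iterating the charts gives coordinates $(y_1,r_1,\dots,y_k,r_k,y_{k+1})$ near any point of $M$. The map $(y_1,r_1,r_1y_2,r_1r_2,\dots,r_1\cdots r_ky_{k+1})$ sends the interior of a coordinate box onto a convex polytope, and the differentials of its components form a frame of $\wT M$. So $M^\circ$ is a finite union of open sets on which $g$ is comparable to the Euclidean metric of a convex polytope. Rellich's theorem and Nash's inequality therefore hold. Thus $\Delta$ has an orthonormal basis of real eigenfunctions $\phi_j$, with eigenvalues $\lambda_j^2$, and by \cite[\S2.4]{Dav},
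\begin{equation}\label{eq:nash}
\sum_{\lambda_j\leq\Lambda}\phi_j(x)^2\leq C\Lambda^n,\qquad x\in M^\circ,\ \Lambda\geq1 .
\end{equation}

\medskip\noindent\textbf{Solutions.} Put $N=\RR_t\times M$ and $\wT N=\RR\,dt\oplus\wT M$. Let $G$ be the bilinear form on $\wT N$ whose quadratic form is $G(\tau dt+\alpha)=|\alpha|^2-\tau^2$. Norms refer to $dt^2+g$. We write
\[
D=\tfrac hi d,\qquad \cQ(u,u')=\int G(Du,\overline{Du'}) .
\]
Let $\cH(N)$ be $H^1(N^\circ)$ or $H^1_0(N^\circ)$, according to the choice of $\cH$. It is preserved by bi-Lipschitz diffeomorphisms and by multiplication by bounded functions with bounded differential.

Throughout, $u=u_h$ is locally in $\cH(N)$ and solves $h^2(\partial_t^2+\Delta)u=f$. This means that $\cQ(u,u')=\int f\bar u'$ for all compactly supported $u'\in\cH(N)$. We assume that $f$ and $U=(u,Du)$ are polynomially bounded in $L^2$ on compact subsets of $N$. The source $f$ is zero except in the proof of Theorem \ref{thm:D}.

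A fixed distributional solution of \eqref{eq:wave} is regarded as a family by discarding the eigenfunctions with $\lambda_j>\Lambda$, where $\Lambda$ is the power of $2$ in $[2/h,4/h)$. This does not affect time frequencies near $-1/h$.

\section{Generalized geodesics}\label{sec:geod}

Let $\pi:\wT M\to\bigsqcup_ST^*S$ be the map which is the identity over $M^\circ$ and sends $\eta\cdot dy+\xi dr+r\zeta$, at $r=0$, to $(y,\eta)$. An \emph{observable} is a function
\[
b=\varphi+\sigma_V,\qquad \sigma_V(\alpha)=\alpha(V),\quad\varphi\in\cO(M),\ V\in\cV(M).
\]
Observables factor through $\pi$, and finitely many of them separate the points of its range. The set $\Sigma$ is the image of the unit sphere bundle under $\pi$, with the quotient topology. It is compact, and finitely many observables embed it in a Euclidean space. Put
\[
\dot b(\alpha)=\langle d\varphi,\alpha\rangle+\tfrac12(L_Vg)(\alpha^\sharp,\alpha^\sharp)-\tfrac12(\dv V)(|\alpha|^2-1).
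\]
On unit covectors over $M^\circ$ this is the derivative of $b$ along the geodesic flow. For $q\in\Sigma$ set
\begin{equation}\label{eq:m}
\fm(b,q)=\sup_{\mu\in\RR}\ \inf_{\alpha\in\pi^{-1}(q)}\big(\dot b(\alpha)+\mu(|\alpha|^2-1)\big).
\end{equation}

\begin{lem}\label{lem:m}
The function $\fm(b,q)$ is positively homogeneous and superadditive in $b$. It is bounded and lower semicontinuous in $q$.
\end{lem}

\begin{proof}
We have $|\dot b|\leq C(1+|\alpha|^2)$. Taking $\mu=C$ gives $\fm\geq-2C$, and taking $|\alpha|=1$ gives $\fm\leq2C$. The assertions about $b$ are clear.

Let $\fm(b,q)>c$. After increasing a suitable $\mu$ slightly, we have for some $\delta>0$
\begin{equation}\label{eq:coercive}
\dot b(\alpha)-c+\mu(|\alpha|^2-1)\geq\delta(1+|\alpha|^2),\qquad\alpha\in\pi^{-1}(q).
\end{equation}
Write the left side as $P(1,\alpha)$, with $P$ a quadratic form on $\RR\oplus\wT M$. Over each point of $M$, the form $P$ is positive definite on the span of the vectors $(1,\alpha)$ with $\pi(\alpha)=q$. If $\pi(\alpha_j)\to q$, every limit point of the normalized vectors $(1,\alpha_j)$ lies in such a span. So $P(1,\alpha_j)>0$ for large $j$, and $\fm(b,\cdot)\geq c$ near $q$.
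\end{proof}

\begin{defn}
A \emph{generalized geodesic} is a continuous curve $\gamma$ in $\Sigma$ such that, for every observable $b$ and all $t_1<t_2$,
\begin{equation}\label{eq:geod}
b(\gamma(t_2))-b(\gamma(t_1))\geq\int_{t_1}^{t_2}\fm(b,\gamma(t))\,dt .
\end{equation}
Its length is that of its interval of definition. It is closed if it has positive length and its two endpoints coincide in $\Sigma$.
\end{defn}

Applying \eqref{eq:geod} to $\pm b$ shows that $b\circ\gamma$ is Lipschitz, uniformly in $\gamma$. By Lemma \ref{lem:m} and Fatou's lemma, \eqref{eq:geod} passes to uniform limits. So the generalized geodesics on a compact interval form a compact set. They have the properties by which generalized rays are defined in \cite{Leb}:

\begin{prop}\label{prop:geod}
Let $\gamma(t_0)=(y_0,\eta_0)\in T^*S$ and $\kappa=(1-|\eta_0|^2)^{1/2}$. In any chart, $y'(t_0)=\eta_0^\sharp$ and $r(t)=\kappa|t-t_0|+o(|t-t_0|)$. If $\kappa>0$, then $\xi(t)\to\pm\kappa$ as $t\to t_0^\pm$. If $\kappa=0$, then $\eta'(t_0)=-\frac12\partial_y|\eta_0|_y^2$. In particular, $\gamma$ follows the geodesic flow over $M^\circ$.
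\end{prop}

\begin{proof}
By semicontinuity, the lower derivative of $b\circ\gamma$ at $t_0$ is at least $\fm(b,\gamma(t_0))$. On $\pi^{-1}(\gamma(t_0))$, formula \eqref{eq:metric} gives
\begin{gather*}
|\alpha|^2-1=\xi^2+|\zeta|^2-\kappa^2,\qquad \dot y=\eta_0^\sharp,\qquad \dot r=\xi,\\
\dot\sigma_{r\partial_r}=\xi^2+|\zeta|^2-\tfrac{\nu+1}2(|\alpha|^2-1).
\end{gather*}
Hence $y'(t_0)=\eta_0^\sharp$, $(r\xi)'(t_0)=\kappa^2$ and $r(t)\leq(\kappa+o(1))|t-t_0|$. Since $|\xi|\leq\kappa+o(1)$ on $\Sigma$ near $\gamma(t_0)$, the assertions on $r$ and $\xi$ follow. If $\kappa=0$, then $\dot\eta=-\frac12\partial_y|\eta_0|^2_y+O(|\alpha|^2-1)$ on the fibre, and it suffices to take $\mu$ large in \eqref{eq:m}.
\end{proof}

\section{Averaged flows and a commutator identity}\label{sec:calc}

We work in two settings at once. Each consists of a weight $\varrho$, a Lie algebroid $\cA$, an exponent $\varepsilon$ and a set of functions on $\cA^*$ called \emph{generators}. For a section $V$ of $\cA$ and $\beta\in\cA^*$ we write $\lambda_V(\beta)=\beta(V)$.

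\begin{enumerate}
\item[(b)] Here $\varrho=1$, $\cA={}^bTN$ and $\varepsilon=1$. The generators are $t$, the elements of $\cO(M)$, and the $\lambda_V$ with $V=\partial_t$ or $V\in\cV(M)$.
\item[(e)] We fix a chart, assume \eqref{eq:NC}, and work over $\cN$. Here $\varrho=r$, and $\cA$ is spanned by $r\partial_t,r\partial_y,r\partial_r$ and ${}^bTZ$. The generators are $t,y,r$, the elements of $\cO(Z)$, and the $\lambda_V$ with $V=r\partial_t,r\partial_{y_j},r\partial_r$ or $V\in\cV(Z)$. We put $r_h=h^{1-\varepsilon}$.
\end{enumerate}
The notation $\lesssim$ allows a constant factor in (b), and a factor $C|\log h|^C$ in (e).

Define $\iota:\wT N\to\cA^*$ by $\iota(\alpha)(V)=\alpha(V)/\varrho$. This map is smooth. We now let $\pi$ identify the elements of $\wT N$ on which all generators, composed with $\iota$, agree. In (b), $\pi$ retains $t$, $\tau$ and a point of $\bigsqcup T^*S$. In (e), it retains $(t,y,r,\tau,\eta,\xi)$ and the image of $\zeta$ under the map $\pi$ of the link. The characteristic set is $\cC=\pi(\{G=0\})$.

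A \emph{system} is a finite family $\bb$ of generators such that $\bb\circ\iota$ has the same fibres as $\pi$, and whose vector fields $V_1,\dots,V_m$ span $\cA$. We always include the explicitly listed generators. The map $\bb:\cA^*\to\RR^l$ is proper over compact subsets of the region where we work, and it embeds $\cC$.

\medskip\noindent\textbf{Operators.} A metric on $\cA$ has bounded geometry on the interior \cite{ALN}. Concretely, the interior is covered, with bounded overlap, by coordinate balls $B_i$ of a small fixed size, on which $\varrho$ is comparable to a constant $\varrho_i$. One uses the logarithms of the boundary defining functions, and in (e) one replaces $(t,y)$ by $(t-t_i,y-y_i)/\varrho_i$.

A \emph{symbol} is an $h$-dependent function on $\cA^*$, possibly bundle valued, whose derivatives in these coordinates are $\lesssim1$ on compact subsets of $\cA^*$. Let $\Psi$ consist of the sums over $i$ of semiclassical pseudodifferential operators on $B_i$, with Planck constant $h/\varrho_i$, whose full symbols obey these bounds and are supported in a fixed compact subset of $\cA^*$. We allow compactly supported remainders of $L^2$ norm $O(h^\infty)$. In (e), symbols are only considered for $r\geq r_h/4$. Full symbols are required to be supported there, and kernels in $r\geq r_h/8$.

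Since $h/\varrho_i\leq Ch^\varepsilon$, the usual calculus \cite[Ch.~4]{Zwo} applies ball by ball. So $\Psi$ is an algebra, stable under adjoints for
\[
\langle U,U'\rangle_\varrho=\int\langle U,U'\rangle\,\varrho^{-1},
\]
and its elements have norm $\lesssim1$. An operator $\Op(a)$ is determined by its principal symbol $a$ modulo $h^\varepsilon\Psi$, and elliptic elements have microlocal parametrices. We normalize symbols so that $\frac h{i\varrho}V$ corresponds to $\lambda_V$. The support of an operator means that of its full symbols.

Let $K^s\subset\cA^*$ be the complement of the set of points having a neighbourhood, independent of $h$, such that $\|AU\|_\varrho\lesssim h^s$ for every $A\in\Psi$ supported in it. This set is closed and increases with $s$. It misses any given compact set when $s$ is very negative. The set $\WF(f)\subset\cA^*$ is defined in the same way from $f$ and the bound $O(h^\infty)$.

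In (e) we only use orders up to the $s$ of \eqref{eq:NC}. That hypothesis enters only through the consequence
\begin{equation}\label{eq:inner}
\|AU\|_\varrho\lesssim h^s\quad\text{if $A\in\Psi$ is supported in $\{r\leq r_h/2\}$}.
\end{equation}

\medskip\noindent\textbf{Basic symbols.} A real function $a(x,\lambda)$, with $x\in N^\circ$ and $\lambda\in\RR^m$, is \emph{basic} if both $a$ and the $\wT N$-valued function $\varrho\,d_xa$ satisfy the symbol bounds. We regard it as a symbol by putting $\lambda_j=\lambda_{V_j}$. Smooth $h$-independent functions of finitely many generators are basic, and we call them \emph{elementary}.

Put $\nabla a=\varrho\,d_xa-(\lambda\cdot\partial_\lambda a)\,d\varrho$. We define quadratic and linear forms in $(U_0,U_1)\in\RR\oplus\wT_xN$ by
\begin{align}
\sH_a&=U_0\,G(\nabla a,U_1)-\tfrac12\sum_j\partial_{\lambda_j}a\,\big(L_{V_j}G+(\dv V_j)G\big)(U_1),\label{eq:H}\\
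\cR_j&=\iota(U_1)(V_j)-\lambda_jU_0 .\notag
\end{align}
We also write $G$ for $G(U_1)$. Quadratic forms are identified with symmetric matrices, so that $\sH_a$, $G$ and $\cR_j^2$ are matrix valued symbols. The map $a\mapsto\sH_a$ obeys the chain rule.

For small $v\in\RR^m$ let $\Phi_v=\exp(\sum v_jV_j)$. Fix $\chi_0\in C_c^\infty(\RR^m)$ with small support and equal to $1$ near $0$. For $a$ compactly supported, set
\[
k_a(x,v)=\chi_0(v)(2\pi h)^{-m}\int e^{-iv\cdot\lambda/h}a(x,\lambda/\varrho(x))\,d\lambda .
\]
Integration by parts and differentiation give
\begin{equation}\label{eq:k}
v_jk_a=\frac h{i\varrho}k_{\partial_{\lambda_j}a},\qquad d_xk_a=\frac1\varrho k_{\nabla a}.
\end{equation}

\begin{lem}\label{lem:flows}
Let $a(x,\lambda)$ satisfy the symbol bounds and have compact support, contained in $\{r\geq r_h/4\}$ in case \emph{(e)}. Let $E(x,v)$ be a smooth bundle map. Then $\int k_a(\cdot,v)E(\cdot,v)\Phi_v^*\,dv$ belongs to $\Psi$. It is supported in $\supp a$ and has principal symbol $aE(\cdot,0)$.
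\end{lem}

\begin{proof}
Work in $B_i$, absorb into $E$ the action of $\Phi_v$ on the bundle, and put $\hbar=h/\varrho(x)$. We have $\Phi_v(x)=x+J(x,v)v$. The columns of $J(x,0)$ are the $V_j$, so $\partial_v\Phi_v$ is uniformly surjective for small $v$. The left symbol of the operator at the frequency $\beta/\hbar$ is
\[
(2\pi\hbar)^{-m}\iint e^{iv\cdot({}^tJ(x,v)\beta-\lambda)/\hbar}\chi_0(v)E(x,v)a(x,\lambda)\,d\lambda\,dv .
\]
For large $|\beta|$, the $v$-gradient of the phase is at least $c|\beta|$. The integral and its derivatives are then $O((\hbar/|\beta|)^\infty)$. For bounded $\beta$, replace $\lambda$ by $\lambda+{}^tJ(x,v)\beta$, so that the phase becomes $-v\cdot\lambda$. Stationary phase gives an expansion in powers of $\hbar$. Its terms involve derivatives of $a$ at $(x,{}^tJ(x,0)\beta)$, and the first one is $aE(\cdot,0)$.
\end{proof}

\begin{prop}\label{prop:null}
Let $\Omega\subset\cA^*$ be compact and disjoint from $K^s\cup\WF(f)$. Let $a,a'$ be basic symbols as in Lemma \ref{lem:flows}, supported in $\Omega$. If $P$ is one of $a\sH_a$, $aa'G$, $aa'\cR_j^2$, then
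\[
|\langle\Op(P)U,U\rangle_\varrho|\lesssim h^{2s+\varepsilon}.
\]
\end{prop}

\begin{proof}
An element of $h^\varepsilon\Psi$ supported in $\Omega$ contributes $\lesssim h^{2s+\varepsilon}$, so only principal symbols matter. The case $aa'\cR_j^2$ follows from the identity $\iota(Du)(V_j)=\frac h{i\varrho}V_ju$.

Let $k=k_a$ and $A=\int k\,\Phi_v^*\,dv$. Then $Au\in\cH(N)$. Since $D\Phi_v^*=\Phi_v^*D$, Lemma \ref{lem:flows} and \eqref{eq:k} show that $(Au,DAu)=\mathbf AU$, where $\mathbf A\in\Psi$ has the scalar principal symbol $a$. For $u'\in\cH(N)$, the Leibniz rule gives
\begin{multline*}
\cQ(k\Phi_v^*u,u')=\cQ(\Phi_v^*u,\bar ku')\\
+\frac hi\int\Big(G(d_xk,\overline{Du'})\,\Phi_v^*u+G(d_xk,\Phi_v^*Du)\,\bar u'\Big).
\end{multline*}
Let $\mathbf G$ be the product of $G$ with the volume density, and let $\cQ_v$ be the form defined by $\Phi_v^*\mathbf G$. The function $\Phi_v^*u$ solves the pulled back equation. Hence $\int\cQ_v(\Phi_v^*u,\bar ku')\,dv$ is the pairing with $u'$ of $A''f$, for some $A''\in\Psi$ supported in $\Omega$. It is thus $O(h^\infty)\|u'\|$. Moreover
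\[
\mathbf G-\Phi_v^*\mathbf G=-\sum_jv_j\mathbf G_j(v),\qquad\mathbf G_j(0)=L_{V_j}\mathbf G,
\]
where each $\mathbf G_j$ is the volume density times a smooth bilinear form on $\wT N$. We substitute this in $(\cQ-\cQ_v)(\Phi_v^*u,\bar ku')$, integrate in $v$, and use \eqref{eq:k}. The term containing $v_jd_xk$ carries an extra factor $h/\varrho$. With $U'=(u',Du')$ we obtain
\begin{equation}\label{eq:comm}
\frac ih\cQ(Au,u')=2\langle RU,U'\rangle_\varrho+O(h^\infty)\|u'\|,
\end{equation}
where $R\in\Psi$ is supported in $\Omega$ and has principal symbol $\sH_a$.

Take $u'=Au$. The left side of \eqref{eq:comm} is then purely imaginary, while $\mathbf A^*R$ has the symmetric symbol $a\sH_a$. Taking real parts settles the first case.

Finally take $u'=\varrho^{-1}A'u$, where $A'$ is built from $a'$. By \eqref{eq:comm}, $|\cQ(Au,u')|\lesssim h^{2s+\varepsilon}$. Up to an error of the same size, $\cQ(Au,u')$ equals $\langle\Op(aa'G)U,U\rangle_\varrho$.
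\end{proof}

\section{A minimum principle and the propagation of singularities}\label{sec:prop}

Let $O\subset\RR^l$ be open and bounded, and put $\cB=\bb^{-1}(\overline O)$ and $\partial\cB=\bb^{-1}(\partial O)$. We assume that $\cB$ is compact and misses $\WF(f)$. A basic symbol $F$ is \emph{monotone on $\cB$} if there are a sign, a basic symbol $\mu$ and a number $0\leq C_h\lesssim1$ such that, as quadratic forms,
\begin{equation}\label{eq:mono}
P:=\pm\sH_F+\mu G+C_h\sum_j\cR_j^2\gtrsim1\quad\text{on }\cB .
\end{equation}

\begin{prop}[Minimum principle]\label{prop:min}
Let $F$ be monotone on $\cB$, and suppose that it converges uniformly on $\cB$ to a continuous function $F_0$ as $h\to0$. For every $\beta\in K^s\cap\cB$ there is $\beta'\in K^s\cap\partial\cB$ with $F_0(\beta')\leq F_0(\beta)$.
\end{prop}

\begin{proof}
Suppose not. Then for some $c_1>F_0(\beta)$, the compact set $K^s\cap\cB\cap\{F_0\leq c_1\}$ misses $\partial\cB$. Choose $\chi_1\in C_c^\infty(O)$ equal to $1$ near its image under $\bb$, and put $\chi=\chi_1\circ\bb$. In (e), multiply $\chi$ by a smooth function of $r/r_h$ which vanishes for $r\leq0.3\,r_h$ and equals $1$ for $r\geq0.4\,r_h$. We claim that
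\begin{equation}\label{eq:claim}
K^{s'}\cap\cB\cap\{F_0<c_1\}=\emptyset
\end{equation}
for all $s'\leq s$, which is a contradiction. This holds for very negative $s'$. We assume it for some $s'$ and prove it for $s''=\min(s,s'+\varepsilon/2)$.

Let $\psi(x)=e^{-1/x}$ for $x>0$ and $\psi(x)=0$ otherwise. Fix $c<c'<c_1$, and put
\[
a=\chi\,\psi(c-F),\qquad a'=\chi\,\sqrt{\psi\psi'}\,(c-F).
\]
These symbols are basic. For small $h$ they are supported in $\cB\cap\{F_0\leq c'\}$, which misses $K^{s'}$. By the chain rule,
\[
a\sH_a=-a'^2\sH_F+\chi\,\psi(c-F)^2\,\sH_\chi .
\]
The last term is the sum of a symbol supported in a compact set disjoint from $K^s$ and of a symbol to which \eqref{eq:inner} applies. It therefore contributes $\lesssim h^{2s}$. Proposition \ref{prop:null} now gives
\[
|\langle\Op(a'^2P)U,U\rangle_\varrho|\lesssim h^{2s}+h^{2s'+\varepsilon}.
\]
By \eqref{eq:mono}, $P^{1/2}$ and its inverse are symbols on $\cB$. It follows that $\|\Op(a'P^{1/2})U\|_\varrho\lesssim h^{s''}$.

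This operator is elliptic near every point of $K^s\cap\cB\cap\{F_0<c\}$, apart from the region $r\leq0.4\,r_h$, which is covered by \eqref{eq:inner}. So none of these points lies in $K^{s''}$. Since $K^{s''}\subset K^s$ and $c<c_1$ is arbitrary, \eqref{eq:claim} holds for $s''$.
\end{proof}

For a basic symbol $F$ and $\alpha\in\wT N$, let $\dot F(\alpha)$ be the value on $(1,\alpha)$ of the form $\sH_F$ at the point $\iota(\alpha)$. For $F$ elementary and $q\in\cC$, put
\[
\fm(F,q)=\sup_{\mu\in\RR}\ \inf_{\alpha\in\pi^{-1}(q)}\big(\dot F(\alpha)+\mu G(\alpha)\big).
\]
In (b), at $\tau=-1$, this extends \eqref{eq:m}. The number $\tau$ is constant on the fibres of $\pi$, and
\begin{equation}\label{eq:norm}
1+|\alpha|^2=1+2\tau^2+G(\alpha).
\end{equation}
So Lemma \ref{lem:m} and \eqref{eq:coercive} remain valid, locally in $q$, with the same proof.

\begin{cor}\label{cor:visc}
Away from $\bb(\WF(f))$, the following hold.
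\begin{enumerate}
\item We have $\bb(K^s)\subset\bb(\cC)$. Thus $\bb(K^s)$ is the image of the closed set
\[
\cK^s=\{q\in\cC\ ;\ \iota(\pi^{-1}(q))\cap K^s\neq\emptyset\}.
\]
\item If $F$ is elementary and $F|_{\cK^s}$ has a local minimum at $q$, then $\fm(F,q)\leq0$ and $\fm(-F,q)\leq0$.
\end{enumerate}
\end{cor}

\begin{proof}
For $c\in\RR^l$, let $E_c$ be the common kernel of the $\cR_j$ over the compact set $\bb^{-1}(c)$. Suppose that a continuous quadratic form is positive definite on $E_c$. By compactness, adding a large multiple of $\sum\cR_j^2$ makes it positive definite over $\bb^{-1}(\overline O)$, for a small ball $O$ centred at $c$.

(1) Let $c\notin\bb(\cC)$. On $E_c\cap\{U_0=0\}$ the $dt$ component of $U_1$ vanishes, so $G$ is positive definite there. The covectors $\alpha$ with $(1,\alpha)\in E_c$, if there are any, form a fibre of $\pi$ on which $G$ has no zero. This fibre is either a single covector, or a union of affine spaces of positive dimension on which $G$ tends to $+\infty$. In every case $G$ is definite on $E_c$, with a fixed sign. Hence $\delta|\bb-c|^2$ is monotone for small $\delta>0$, and Proposition \ref{prop:min} shows that $c\notin\bb(K^s)$.

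(2) Enlarge the system so that $F$ is a function of $\bb$. Put $c=\bb(q)$ and $F_1=F+|\bb-c|^2$. Then $F_1|_{\cK^s}$ has a strict local minimum at $q$, and $\sH_{F_1}=\sH_F$ on $\bb^{-1}(c)$. If $\fm(\pm F,q)>0$, then by \eqref{eq:coercive} some form $\pm\sH_F+\mu G$ is positive definite on $E_c$. So $F_1$ is monotone near $\bb^{-1}(c)$, which contradicts Proposition \ref{prop:min}.
\end{proof}

\begin{defn}
In setting (b), we put $\WF^s(u)=\cK^s\cap\{\tau=-1\}\subset\RR\times\Sigma$.
\end{defn}

\begin{prop}\label{prop:curves}
Through every $q\in\cK^s$ with $\bb(q)\notin\bb(\WF(f))$ passes a continuous curve $\Gamma$ in $\cK^s$ such that
\begin{equation}\label{eq:curve}
F(\Gamma(\varsigma_2))-F(\Gamma(\varsigma_1))\geq\int_{\varsigma_1}^{\varsigma_2}\fm(F,\Gamma(\varsigma))\,d\varsigma
\end{equation}
for all elementary $F$ and all $\varsigma_1<\varsigma_2$. It can be continued in both directions as long as it stays in a compact subset of the region where we work, away from $\bb(\WF(f))$.
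\end{prop}

\begin{proof}
Let $\mathbf F$ be a finite family of elementary functions containing a fixed system $\bb$. Identify $\cK^s$, near $q$, with its image under $\mathbf F$. Call a vector $w$ \emph{admissible} at $q'$ if $c\cdot w\geq\fm(c\cdot\mathbf F,q')$ for all vectors $c$. Admissible vectors are locally bounded. By Lemma \ref{lem:m} and the Hahn--Banach theorem, for each $c$ one of them achieves equality.

Given $\delta>0$, we construct a polygon starting at $x_0=q$. Let $q_i$ be a point of $\cK^s$ nearest to $x_i$. Corollary \ref{cor:visc}, applied to $|\mathbf F-x_i|^2$, gives $\fm((x_i-q_i)\cdot\mathbf F,q_i)\leq0$. So there is a vector $w_i$, admissible at $q_i$, with $(x_i-q_i)\cdot w_i\leq0$. Put $x_{i+1}=x_i+\delta w_i$. Then
\[
|x_{i+1}-q_{i+1}|^2\leq|x_{i+1}-q_i|^2\leq|x_i-q_i|^2+C\delta^2 .
\]
Hence $|x_i-q_i|^2\leq CT\delta$ for $i\delta\leq T$. The $\bb$-components of the $w_i$ are bounded independently of $\mathbf F$. So there is $T>0$, independent of $\mathbf F$ and locally uniform in $q$, such that for small $\delta$ the $q_i$ stay near $q$.

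Let $\delta\to0$. A subsequence of the polygons converges to a curve $[0,T]\to\cK^s$. By semicontinuity and Fatou's lemma, it satisfies \eqref{eq:curve} for all $F$ in the span of $\mathbf F$. The curves issued from $q$ with this property form a nonempty compact set, which decreases as $\mathbf F$ grows. Any curve in the intersection of these sets will do.

For negative times, use the other sign in Corollary \ref{cor:visc} and put $x_{i-1}=x_i-\delta w_i$. Concatenation gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
In (b) we have $\dot\tau=0$ and $\dot t=-\tau$. So a curve of Proposition \ref{prop:curves} which starts at $\tau=-1$ stays there and is parametrized by $t$. It is the graph of a generalized geodesic, defined on $\RR$ because $\Sigma$ is compact. The case $s=\infty$ follows from the compactness of the set of generalized geodesics.
\end{proof}

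\section{Radial points and geometric continuation}\label{sec:geom}

We now prove Theorem \ref{thm:B}. We use setting (e) and write $\cK=\cK^s$. Over compact subsets of $\{r>0\}$ the two calculi differ only by logarithms. So for $s'<s$,
\begin{equation}\label{eq:compare}
\WF^{s'}(u)\subset\cK\cap\{\tau=-1\}\subset\WF^s(u)\qquad\text{over }\cN\cap\{r>0\}.
\end{equation}
Put
\[
z=(t,y,\tau,\eta),\qquad z_0=(t_0,y_0,-1,\eta_0),\qquad p=\tau^2-|\eta|_y^2-\xi^2,
\]
and let $\kappa=(1-|\eta_0|^2)^{1/2}>0$. For $\theta\in\hat Z$, the \emph{radial points} $R_\pm(\theta)\in\cC$ are the points over $\theta$ with $z=z_0$, $r=0$, $\xi=\pm\kappa$ and $\zeta=0$.

In the following formulas $z$ and $\xi$ are bounded, $\zeta$ is arbitrary, and $O(\rho)$ stands for a quantity bounded by $C\rho(1+|\alpha|^2)$. Let $\varphi\in\cO(Z)$ and $W\in\cV(Z)$. From \eqref{eq:metric} and \eqref{eq:H} we get
\begin{equation}\label{eq:dots}
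\begin{gathered}
G=|\zeta|^2-p+O(r),\qquad\dot\tau=0,\qquad\dot z=O(r),\qquad\dot r=r\xi+O(r^2),\\
\dot\xi=|\zeta|^2-\tfrac{\nu+1}2G+O(r),\qquad\dot\varphi=\langle d\varphi,\zeta\rangle_{k_y}+O(r),\\
\dot\lambda_W=\tfrac12(L_Wk_y)(\zeta^\sharp,\zeta^\sharp)-\tfrac12(\dv_{k_y}W)G-\xi\lambda_W+O(r).
\end{gathered}
\end{equation}
In particular,
\begin{equation}\label{eq:pdot}
\dot p=-2\xi p+(\nu-1)\xi G+O(r).
\end{equation}
So the radial points are saddles: $p$ grows when $r$ decays, and conversely. The difficulty is that a trajectory can spend a long time near them, during which $\theta$ drifts at a speed of order $\sqrt p$.

Fix a small $\delta>0$ and let
\[
\cU_\pm=\{|z-z_0|\leq\delta,\ r\leq\delta,\ |p|\leq\delta,\ \pm\xi>0\},
\]
so that $|\xi|\geq\kappa/2$ on $\cU_\pm$. For $0\leq\omega\leq1$ and $\vartheta\in\cO(Z)$ define
\begin{gather*}
e=(p^2+r^2+\omega^4)^{1/4},\qquad \ell=\sqrt r+\omega\log r,\qquad L_\omega=C_1e-C_2\ell,\\
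\Theta=\vartheta+C_3|z-z_0|^2+C_4(\tau+1)^2 .
\end{gather*}

\begin{lem}\label{lem:lyap}
There is $C_1>0$, depending on $\vartheta$, such that the following hold for all $C_3,C_4\geq0$ and all $C_2$ larger than a constant depending on $C_1$ and $C_3$.
\begin{enumerate}
\item Let $\omega=|\log h|^{-2}$. Both symbols $\Theta\pm L_\omega$ are basic and monotone on compact subsets of $\cU_+$ and of $\cU_-$. They converge uniformly to $\Theta\pm L_0$.
\item Along generalized geodesics, $\Theta+L_0$ is nondecreasing in $\cU_-\cap\{r>0\}$ and nonincreasing in $\cU_+\cap\{r>0\}$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\equiv$ and $\succeq$ for equality and inequality modulo $\mu G$, where $\mu$ is a function of $(z,r,\xi)$. When $\omega=|\log h|^{-2}$ we have $e\geq|\log h|^{-2}$, so $L_\omega$ and all the multipliers $\mu$ below are basic. By \eqref{eq:norm}, $\pm O(\rho)\succeq-C\rho$.

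We use the inequalities $|p|\leq e^2$, $\sqrt r\leq e$, $\omega\leq e$, and their consequence $0\leq e-p^2/e^3\leq\sqrt r+\omega$. By \eqref{eq:dots} and \eqref{eq:pdot},
\[
\dot e=\frac{p\dot p+r\dot r}{2e^3}\equiv-\xi e+O(\sqrt r+\omega),\qquad
\dot\ell=(\tfrac12\sqrt r+\omega)(\xi+O(r)).
\]
Moreover
\[
2|\zeta|\leq e+\frac{|\zeta|^2}e\equiv e+\frac pe+O(\sqrt r),
\]
so $\pm\dot\Theta\succeq-Ce-CC_3r$. If $\delta$ is small, we conclude that
\[
-(\sgn\xi)\dot L_\omega\pm\dot\Theta\succeq\big(\tfrac\kappa2C_1-C\big)e+\big(\tfrac\kappa8C_2-CC_1-CC_3\big)(\sqrt r+\omega).
\]
Choose $C_1$ and then $C_2$ large. Using \eqref{eq:norm} once more, we get
\begin{equation}\label{eq:lyap}
-(\sgn\xi)\dot L_\omega\pm\dot\Theta+\mu G\geq\omega(1+|\alpha|^2).
\end{equation}

(1) The symbols involved do not depend on the $\lambda_W$, and \eqref{eq:lyap} holds for all $\zeta$. So the corresponding quadratic form is at least $\omega$ on the common kernel of the $\cR_j$ attached to $r\partial_t,r\partial_y,r\partial_r$. The distance to this kernel is bounded by $C\sum|\cR_j|$. Hence \eqref{eq:mono} holds with $C_h$ a large power of $|\log h|$. The convergence follows from $\omega|\log r|\leq C/|\log h|$ for $r\geq r_h/4$.

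(2) For $r>0$, the function $F=\Theta+L_0$ is a smooth function of $t$ and of observables. By the chain rule and \eqref{eq:geod}, the derivative of $\pm F$ along a generalized geodesic is almost everywhere at least $\fm(\pm F,\cdot)/r$. Now use \eqref{eq:lyap} with $\omega=0$.
\end{proof}

Part (2), which does not involve $u$, shows that directions are well defined. Indeed, let $\gamma(t_0)=q_0$. By Proposition \ref{prop:geod}, as $t\to t_0^\pm$ the point $\gamma(t)$ lies in $\cU_\pm\cap\{r>0\}$, and $p$ and $L_0$ tend to $0$. Taking $\Theta=\vartheta$, we see that $\vartheta\circ\gamma$ has one-sided limits for every $\vartheta\in\cO(Z)$. So $\gamma(t)$ converges in $\cC$ to radial points $R_\pm(\theta_\pm)$. These $\theta_\pm$ are its outgoing and incoming directions.

\begin{proof}[Proof of Theorem \ref{thm:B}]
By \eqref{eq:compare}, $R_+(\theta_+)\in\cK$. We go backwards from this point in three steps. In the sets $\cB$ below, the generators which are not mentioned are restricted by bounds so large that they are not attained on $\cC$.

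\smallskip\emph{Step 1: leaving the outgoing radial point.} Choose $\vartheta\geq0$ in $\cO(Z)$ which vanishes only at $\theta_+$. For $0<p_1<\delta$, apply Proposition \ref{prop:min} to $\Theta-L_\omega$ on $\cU_+\cap\{|p|\leq p_1\}$. The limit function vanishes at $R_+(\theta_+)$, and $(p^2+r^2)^{1/4}\leq\sqrt{p_1}+\sqrt r$. So there is a point of $\cK\cap\partial\cB$ where
\[
\vartheta+C_3|z-z_0|^2+(C_2-C_1)\sqrt r\leq C_1\sqrt{p_1}.
\]
When $C_3$ and $C_2$ are large, this point must lie on the face $|p|=p_1$. Let these constants tend to infinity, and recall that $p\geq0$ on $\cC\cap\{r=0\}$. We obtain $q_1\in\cK$ with
\begin{equation}\label{eq:q1}
r=0,\qquad z=z_0,\qquad\xi>0,\qquad p=p_1,\qquad\vartheta\leq C_1\sqrt{p_1}.
\end{equation}

\smallskip\emph{Step 2: crossing the link.} Let $\Gamma$ be a curve through $q_1$ given by Proposition \ref{prop:curves}. By \eqref{eq:dots} and Gronwall's lemma it stays in the compact set $\cC\cap\{r=0,\ z=z_0\}$, so it is defined on $\RR$. On this set $G=|\zeta|^2-p$ and $\dot\xi\equiv p=\kappa^2-\xi^2$. After a translation of the parameter we thus have
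\[
\xi=\kappa\tanh(\kappa\varsigma),\qquad\sqrt p=\frac\kappa{\cosh(\kappa\varsigma)},\qquad\int_\RR\sqrt p\,d\varsigma=\pi .
\]
Let $b=\varphi+\sigma_W$ be an observable of the link $(Z,k_{y_0})$. The function $F=\varphi+p^{-1/2}\lambda_W=b(\zeta/\sqrt p)$ is locally elementary where $p>0$. By \eqref{eq:dots} and \eqref{eq:pdot}, at $r=0$ and $z=z_0$,
\[
\dot F=\sqrt p\ \dot b(\zeta/\sqrt p)+\mu G,\qquad G=p\,(|\zeta/\sqrt p|^2-1),
\]
where $\mu$ is constant on the fibres of $\pi$. So $\fm(F,\cdot)$ is $\sqrt p$ times the function \eqref{eq:m} of the link. By \eqref{eq:curve}, the curve $\zeta/\sqrt p$, parametrized by $\int\sqrt p\,d\varsigma$, is a generalized geodesic of the link on $(0,\pi)$. It extends to $[0,\pi]$ by the Lipschitz bounds.

As $\varsigma\to-\infty$, the point $\Gamma(\varsigma)$ tends to $R_-(\theta)$, where $\theta$ is the initial point of this geodesic. Thus $R_-(\theta)\in\cK$. The part of the geodesic after $q_1$ has length $O(\sqrt{p_1})$. By \eqref{eq:q1}, its final point therefore tends to $\theta_+$ as $p_1\to0$. By compactness we obtain a generalized geodesic of length $\pi$ from some $\theta_-$ to $\theta_+$, with $R_-(\theta_-)\in\cK$.

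\smallskip\emph{Step 3: leaving the incoming radial point.} Now let $\vartheta\geq0$ vanish only at $\theta_-$. Take $C_3=1$ and fix $C_1,C_2$. The inequality $\Theta+L_0\leq0$ implies
\begin{equation}\label{eq:trap}
\vartheta+|z-z_0|^2+C_4(\tau+1)^2+C_1\sqrt{|p|}\leq C_2\sqrt r .
\end{equation}
Choose $r_1<\delta$ so small that, for $r\leq r_1$, this forces $|z-z_0|<\delta$ and $|p|<\delta$.

For $0<r_2<r_1/2$, apply Proposition \ref{prop:min} to $\Theta+L_\omega$ on $\cU_-\cap\{r\leq r_2\}$. It gives a point of $\cK$ with $\Theta+L_0\leq0$, which must lie on the face $r=r_2$. Letting $C_4\to\infty$, we find such a point with $\tau=-1$. By \eqref{eq:compare} it belongs to $\WF^s(u)$.

By Theorem \ref{thm:A} we can follow a generalized geodesic in $\WF^s(u)$ backwards from this point. By Lemma \ref{lem:lyap}(2), it satisfies \eqref{eq:trap} and stays in $\cU_-$ until $r$ reaches $r_1$. Meanwhile $-C\leq dr/dt\leq-\kappa/4$, by \eqref{eq:dots}. Let $r_2\to0$. A subsequence of these curves converges to a generalized geodesic in $\WF^s(u)$ which arrives at $q_0$ at time $t_0$. Along it $\vartheta\leq C_2\sqrt r$, so its incoming direction is $\theta_-$.
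\end{proof}

\section{The fundamental solution and the wave trace}

\begin{proof}[Proof of Theorem \ref{thm:C}]
With our convention,
\[
u^o_h(t,x)=\sum_{\lambda_j\leq\Lambda}\cos(t\lambda_j)\phi_j(x)\phi_j(o),
\]
where $\Lambda\in[2/h,4/h)$ is a power of $2$. Fix a chart, a ball $Y'\Subset Y$, a time $T$ and $\varepsilon\in(0,1)$. Let $I_\Lambda(o)$ be the integral of $|u^o_h|^2+\Lambda^{-2}|du^o_h|^2$ over the set where $|t|\leq T$, $y\in Y'$ and $r\leq4\Lambda^{\varepsilon-1}$.

Choose $\chi(y,r)$ equal to $1$ on this set, supported in $r\leq8\Lambda^{\varepsilon-1}$, with $|d\chi|\leq C\Lambda$. Testing the eigenvalue equation against $\chi^2\phi_j$ gives
\[
\int\chi^2|d\phi_j|^2\leq\int(2\lambda_j^2\chi^2+4|d\chi|^2)\phi_j^2 .
\]
By orthogonality in $o$ and by \eqref{eq:nash},
\[
\int_XI_\Lambda(o)\,do\leq C\sum_{\lambda_j\leq\Lambda}\int_{\supp\chi}\phi_j^2\leq C\Lambda^{n-(1-\varepsilon)(\nu+1)}.
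\]
Summing over the powers of $2$ with the weights $\Lambda^{-n+(1-\varepsilon)(\nu+1)-\varepsilon}$, we find that $I_\Lambda(o)\leq C_o\Lambda^{n-(1-\varepsilon)(\nu+1)+\varepsilon}$ for almost every $o$. This is \eqref{eq:NC} with $2s=\nu-n-(\nu+2)\varepsilon$.

Countably many charts, times and values of $\varepsilon$ suffice, because the functions $r$ of two charts at the same point are comparable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
In a chart centred at a point of $X$, let $V=y\cdot\partial_y+r\partial_r$. Over that point $L_Vg=2g$ and $\dv V=n$, so $\fm(\sigma_V,\cdot)=1$. By semicontinuity, $\sigma_V$ increases strictly along generalized geodesics over a neighbourhood of the point. Finitely many such neighbourhoods cover $X$, and any short generalized geodesic lies over one of them. So $\mathcal L$ is bounded away from $0$. It is closed by compactness.

Let $T>0$ with $T\notin\mathcal L$. We use setting (b) and the corresponding calculus on $M$, and $\bb$ now denotes the spatial part of a system. By compactness there is $\delta\in(0,T/4)$ with the following property: the endpoints of a generalized geodesic of length in $[T-2\delta,T+2\delta]$ have images under $\bb$ at distance greater than $2\delta$. Our previous results hold for arbitrary families, so the bounds derived from them below are uniform in the data.

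Let $\chi\in C_c^\infty({}^bT^*M)$ be equal to $1$ on a large ball bundle. Quantize it, with fixed charts and cutoffs, as an operator $\Op_h(\chi)$ which is microlocally the identity there. Apply Corollary \ref{cor:visc}(1) to the solutions $e^{-it\lambda_j}\phi_j$ with $\lambda_j\leq2/h$. It shows that $(\Op_{h/2}(\chi)-\Op_h(\chi))\phi_j=O(h^\infty)$. We sum this over $h,h/2,h/4,\dots$. Since $\Op_h(\chi)\to1$ strongly, we get
\begin{equation}\label{eq:compact}
(1-\Op_h(\chi))\phi_j=O(h^\infty),\qquad\lambda_j\leq2/h .
\end{equation}
Write $\Op_h(\chi)$ as a finite sum of operators $A_i$ with small supports. Choose $A_i'$ with $A_i'A_i=A_i+O(h^\infty)$ and such that $\bb(\supp A_i')$ has diameter at most $2\delta$.

Let $\chi_1\in C_c^\infty(-\delta,\delta)$ and $\|w\|_{L^2}=1$. Let $u$ be the solution which vanishes for $t<-\delta$ and has the source $f=\chi_1(t)e^{-it/h}A_i'w$. Suppose that $(t,q)\in\WF^s(u)$, with $|t-T|\leq\delta$ and $\bb(q)\in\bb(\supp A_i)$. By the choice of $\delta$, the backward curve given by Proposition \ref{prop:curves} never meets $\bb(\WF(f))$. It thus reaches the region where $u=0$, which is absurd. As $s$ is arbitrary, for $\chi_2\in C_c^\infty(T-\delta,T+\delta)$ we have
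\[
A_i\int\chi_2(t)e^{it/h}u(t)\,dt=O(h^\infty).
\]
By Duhamel's formula this says that $\|A_im_h(\sqrt\Delta)A_i'\|=O(h^\infty)$, where
\[
m_h(\lambda)=\int\varpi(t)e^{it/h}\frac{\sin t\lambda}\lambda\,dt,\qquad\varpi(t)=\int\chi_2(t+t')\chi_1(t')\,dt' .
\]

By \eqref{eq:nash}, the part of $m_h(\sqrt\Delta)$ with $\lambda_j>2/h$ has trace norm $O(h^\infty)$, and the other part has rank $O(h^{-n})$. Together with \eqref{eq:compact}, this gives
\[
\Tr m_h(\sqrt\Delta)=\sum_i\Tr\big(A_im_h(\sqrt\Delta)A_i'\big)+O(h^\infty)=O(h^\infty).
\]
We may take $\varpi$ real with $\varpi(T)\neq0$. The real distribution $\varpi(t)\sum_j\lambda_j^{-1}\sin t\lambda_j$ then has a rapidly decreasing Fourier transform, so it is smooth. Hence the even distribution $\sum_j\cos t\lambda_j$ is smooth near $\pm T$.
\end{proof}

We close with situations to which the four theorems apply.
\begin{enumerate}
\item Conic and edge manifolds, where $Z$ is a closed manifold. Theorems \ref{thm:A} and \ref{thm:B} are then variants of results of \cite{MW,MVW1}.
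\item Compact Riemannian manifolds with corners, with the Dirichlet or the Neumann condition. Here $M$ is obtained by blowing up the corners, and we get variants of results of \cite{Vas,MVW2}.
\item Convex Euclidean, spherical or hyperbolic polytopes of any dimension. They need not be manifolds with corners, as the octahedron shows.
\item Compact cone manifolds of constant curvature, with arbitrary cone angles and a singular locus of any depth.
\item Every compact smoothly stratified pseudomanifold, with any metric of the form \eqref{eq:metric}. Such metrics always exist \cite{ALMP}.
\end{enumerate}

\end{document}
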